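\documentclass[oneside,english]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The noncommutative Carleson-Hunt inequality]{On the failure of the noncommutative Carleson-Hunt inequality}
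\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$ and let $\M$ be a semifinite von Neumann algebra. Denote by $S_Nf$ the partial sums of the Fourier series of $f\in L_p(\T;L_p(\M))$. The noncommutative form of the Carleson-Hunt inequality would assert that
\[
\big\|{\sup_N}^+S_Nf\big\|_p\le \gamma_p\|f\|_p .
\]

We show that this is false for $1<p<4/3$, and so is the corresponding weak type inequality. In fact, there is a continuous function from $\T$ into $L_p$ of the hyperfinite $\mathrm{II}_1$ factor whose partial sums, at every point, remain unbounded after compression by any nonzero projection. The same construction shows that the bilinear Hilbert transform is unbounded on every H\"older triple of Schatten classes in which one exponent is less than $4/3$.
\end{abstract}

\maketitle

\section{Introduction}

This article takes up a question suggested by the work of Wei and Zhang \cite{WZ} on the noncommutative Littlewood-Paley-Stein inequalities. They transfer the square function of a subordinated Poisson semigroup to the translation group of $L_p(\R;L_p(\M))$. They find that the best constant in the upper inequality has order $p$ as $p\to\infty$, whereas its commutative counterpart has order $\sqrt p$ \cite{X}. The Burkholder-Gundy, Doob and maximal ergodic inequalities behave in a similar way \cite{PX1,J,JX}: the constants may deteriorate, but the classical inequality survives for every $1<p<\infty$. We show that this pattern does not extend to the Carleson-Hunt theorem.

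We begin with the commutative facts. For $f\in L_1(\T)$, let
\[
S_Nf(\theta)=\sum_{|k|\le N}\widehat f(k)e^{\ii k\theta},\qquad N\ge0 .
\]
Kolmogorov \cite{K} constructed an integrable function for which these sums diverge everywhere. Carleson \cite{C} and Hunt \cite{H} proved that the operator $f\mapsto\sup_N|S_Nf|$ is bounded on $L_p(\T)$ for all $1<p<\infty$, so that $S_Nf\to f$ almost everywhere for $f\in L_p(\T)$.

For functions with values in a Banach space, one may take the norm before taking the supremum. Hyt\"onen and Lacey \cite{HL} proved the resulting maximal inequality for intermediate UMD spaces, which include the noncommutative $L_p$-spaces with $1<p<\infty$. It has recently been extended to all UMD spaces in \cite{UMD}. These theorems give convergence in norm at almost every point of $\T$. If the values lie in $L_p(\Omega)$, this does not by itself give convergence almost everywhere on $\T\times\Omega$, and it is the latter notion that noncommutative maximal inequalities generalize.

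We now turn to the noncommutative setting. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace, and equip $\mathcal A=L_\infty(\T)\overline\otimes\M$ with the product trace $\tau$. Thus $L_p(\mathcal A)=L_p(\T;L_p(\M))$. Following Pisier and Junge (see \cite{J,JX}), put
\[
\big\|{\sup_N}^+x_N\big\|_p=\inf\big\{\|u\|_{2p}\|v\|_{2p}:\ x_N=uy_Nv,\ \|y_N\|_\infty\le1\big\}.
\]
The Carleson-Hunt theorem suggests three statements about all $f\in L_p(\mathcal A)$, with constants independent of $f$.
\begin{enumerate}[(A)]
\item The strong type inequality $\|\sup_N^+S_Nf\|_p\le\gamma_p\|f\|_p$.
\item The weak type inequality: for every $\lambda>0$ there is a projection $e\in\mathcal A$ such that
\[
\sup_N\|e(S_Nf)e\|_\infty\le\lambda\quad\text{and}\quad \tau(1-e)\le\big(\gamma_p'\|f\|_p/\lambda\big)^p .
\]
\item Bilateral almost uniform convergence: for every $\eps>0$ there is a projection $e\in\mathcal A$ such that $\tau(1-e)<\eps$ and $\|e(S_Nf-f)e\|_\infty\to0$.
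\end{enumerate}
Statement (A) implies (B). All three hold for $1<p<\infty$ when $\M$ is commutative.

There are positive results for several summation methods. Chen, Xu and Yin \cite{CXY} treated Fej\'er, Poisson and Bochner-Riesz means on quantum tori. Hong, Wang and Wang \cite{HWW} developed a general theory for group von Neumann algebras and quantum groups, which includes Dirichlet sums along suitably chosen sequences of finite sets. For noncommutative Vilenkin systems, Ces\`aro means are studied in \cite{JLZZ}, and uniform weak type $(1,1)$ bounds for the individual partial sums are proved in \cite{HZ}. In the negative direction, Hong and Ricard \cite{HR} showed that martingales in $L_p$, $p<2$, need not converge almost uniformly in the stronger, one-sided sense. Bilateral convergence does hold for such martingales, by Cuculescu's theorem \cite{Cu}.

Our main result is an analogue of Kolmogorov's example which exists for exponents larger than $1$.

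\begin{thm}\label{main}
Let $\RR$ be the hyperfinite $\mathrm{II}_1$ factor. There is a function $f$ on $\T$ with the following properties.
\begin{enumerate}[\rm(i)]
\item For every $1\le p<4/3$, $f$ is continuous from $\T$ into $L_p(\RR)$. Its Fourier coefficients belong to $\RR$.
\item For every $\theta\in\T$ and every nonzero projection $e\in\RR$,
\[
\sup_N\|e\,S_Nf(\theta)\,e\|_\infty=\infty .
\]
\end{enumerate}
In particular, {\rm(A)}, {\rm(B)} and {\rm(C)} all fail for $\M=\RR$ and $1<p<4/3$.
\end{thm}

By \cite{HL}, the same function satisfies $\|S_Nf(\theta)-f(\theta)\|_p\to0$ for almost every $\theta$. The two vector-valued readings of Carleson's theorem therefore have different answers.

The obstruction is already present in matrix algebras. We equip $M_\nu$ with its normalized trace.

\begin{thm}\label{matrix}
There is an absolute constant $c>0$ with the following property. For every integer $n\ge2$ there exist $\nu\ge1$ and a trigonometric polynomial $f_n:\T\to M_\nu$ such that
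\[
\|f_n\|_p\lesssim n^{\frac32-\frac2p},\qquad \forall\ 1\le p\le2,
\]
while $\sup_N\|e(S_Nf_n)e\|_\infty\ge c$ for every projection $e\in L_\infty(\T)\otimes M_\nu$ with $\tau(1-e)\le c$. Consequently, {\rm(A)} and {\rm(B)} fail for $\M=B(\ell_2)$ and $1<p<4/3$.
\end{thm}

The construction also applies to the bilinear Hilbert transform. For distinct real numbers $\beta_1,\beta_2,\beta_3$ and matrix-valued Schwartz functions, let
\[
\Lambda(f_1,f_2,f_3)=\int_\R\mathrm{p.v.}\!\int_\R\Tr\big(f_1(t+\beta_1s)f_2(t+\beta_2s)f_3(t+\beta_3s)\big)\frac{ds}{s}\,dt .
\]
For scalar functions, Lacey and Thiele \cite{LT1,LT2} proved that $\Lambda$ is bounded on $L_{q_1}\times L_{q_2}\times L_{q_3}$ whenever $1<q_i<\infty$ and $\sum_i1/q_i=1$. Amenta and Uraltsev \cite{AU} and Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV} obtained vector-valued versions under intermediate UMD assumptions on the three spaces. The next result shows that the UMD property alone is not sufficient. Here $\mathsf S_p$ denotes the Schatten class.

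\begin{corollary}\label{bht}
Let $1<p_1,p_2,p_3<\infty$ satisfy $\sum_i1/p_i=1$ and $\min_ip_i<4/3$. Then for no exponents $1\le q_1,q_2,q_3\le\infty$ is there a constant $C$, independent of the size of the matrices, such that
\[
|\Lambda(f_1,f_2,f_3)|\le C\prod_{i=1}^3\|f_i\|_{L_{q_i}(\R;\mathsf S_{p_i})}.
\]
\end{corollary}

Our construction stops at $p=4/3$, and we make no assertion about (A), (B) or (C) for $p\ge4/3$.

The proof has two parts. In the first, we construct an orthonormal basis in which every vector is cut into $O(n)$ consecutive pieces, and such that a fixed proportion of the total mass of the pieces lies in a subspace of relative dimension $O(1/n)$. This is a lower bound for a square function of the kind that occurs in Rubio de Francia's inequality \cite{RdF}; see \cite{PSX} for the vector-valued problem. What we need is growth of order $n$. It comes from repeatedly interlacing copies of a given basis, and Ramsey's theorem makes all the required interlacings compatible with a single linear order.

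In the second part, we realize the cuts as Fourier partial sums. For this we take $O(n)$ copies of the basis as the factors of a tensor product, and retain a sparse random family of product vectors. The result is a matrix of relative rank at most $n^{-2}$ and $L_2$-norm $O(\sqrt n)$ whose band truncations remain large. These two numbers produce the exponent $\frac32-\frac2p$.

Section \ref{prelim} collects notation and two auxiliary lemmas. Section \ref{square} contains the square function estimate. Section \ref{partial} contains the tensor product construction and the proofs of the three results above.

We write $A\lesssim B$ when $A\le CB$ for an absolute constant $C$, and we put $[m]=\{1,\dots,m\}$. Inner products are linear in the second variable, and $\xi\eta^*$ is the operator $\zeta\mapsto\langle\eta,\zeta\rangle\xi$. The usual trace of a matrix is denoted by $\Tr$, and the normalized trace by $\tr$.

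\section{Preliminaries}\label{prelim}

\subsection{Noncommutative $L_p$-spaces}
If $\tau$ is a normal semifinite faithful trace, then $\|x\|_p=\tau(|x|^p)^{1/p}$, and $\|x\|_\infty=\|x\|$ is the operator norm. We refer to \cite{PX2} for background. For matrices, $\|\cdot\|_p$ always refers to the normalized trace. H\"older's inequality gives
\begin{equation}\label{rank}
\|a\|_p\le\Big(\frac{\operatorname{rank}a}{\nu}\Big)^{\frac1p-\frac12}\|a\|_2,\qquad \forall\ a\in M_\nu,\ 1\le p\le2 .
\end{equation}
For two projections $e$ and $q$, Kaplansky's formula gives
\begin{equation}\label{meet}
\tau(e-e\wedge q)\le\tau(1-q).
\end{equation}
To see that (A) implies (B), write $S_Nf=uy_Nv$ with $\|u\|_{2p}=\|v\|_{2p}$ and take $e=\mathbf 1_{[0,\lambda]}(uu^*)\wedge\mathbf 1_{[0,\lambda]}(v^*v)$.

\subsection{Band truncations}
Let $D=\operatorname{diag}(D_1,\dots,D_\nu)$ have integer entries. For $a\in M_\nu$, put
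\[
\alpha_\theta(a)=e^{-\ii\theta D}ae^{\ii\theta D},\qquad
\Delta_Na=\big(a_{ij}\mathbf 1_{\{|D_j-D_i|\le N\}}\big)_{i,j}.
\]
We call $D_j-D_i$ the \emph{frequency} of the entry $a_{ij}$. The function $f(\theta)=\alpha_\theta(a)$ is a trigonometric polynomial, and
\begin{equation}\label{transfer}
\|f(\theta)\|_p=\|a\|_p,\qquad S_Nf(\theta)=\alpha_\theta(\Delta_Na).
\end{equation}
This is the easy direction of the usual transference between Fourier and Schur multipliers; see \cite{NR}.

\subsection{Cuculescu projections}
For $t\in\Z$, let $E_t$ be the projection of $\ell_2^m$ onto the coordinates $s\le t$. Thus $E_t=0$ for $t\le0$ and $E_t=1$ for $t\ge m$. The following lemma is Cuculescu's construction \cite{Cu} for this family.

\begin{lemma}\label{cuc}
Let $x$ be a projection on $\ell_2^m$ and let $\lambda>0$. There is a projection $q$ such that $\Tr(1-q)\le\lambda^{-1}\Tr x$ and $\|xE_tq\|^2\le\lambda$ for all $t\in\Z$.
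\end{lemma}

\begin{proof}
Put $q_0=1$. For $t=1,\dots,m$, let
\[
p_t=\mathbf 1_{(\lambda,\infty)}(q_{t-1}E_txE_tq_{t-1}),\qquad q_t=q_{t-1}-p_t .
\]
By induction, $1-q_{t-1}\le E_{t-1}$. Hence $q_{t-1}$ commutes with $E_t$, and $p_t\le q_{t-1}E_t$. It follows that $\lambda\Tr p_t\le\Tr(p_tx)$ and $\|xE_tq_t\|^2\le\lambda$. The projections $p_t$ are mutually orthogonal, so $q=q_m$ has the required properties.
\end{proof}

\subsection{Increasing sequences with indistinguishable subsequences}
We need a random increasing sequence all of whose subsequences of a given length have almost the same law. Such distributions are known from the study of comparison-based algorithms; see \cite{GST}. We include a proof of the form that we use. If $g=(g_1<\dots<g_{2m})$ and $A\subset[2m]$, then $g|_A$ denotes the subsequence indexed by $A$.

\begin{lemma}\label{ramsey}
Let $m\ge1$ and $\eps>0$. There is a nonempty finite family $(g^w)_{w\in W}$ of strictly increasing $2m$-tuples of positive integers with the following property. For every $A\subset[2m]$ with $|A|=m$, there is a permutation $\sigma_A$ of $W$ such that
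\begin{equation}\label{match}
g^{\sigma_Aw}|_{[m]}=g^w|_A
\end{equation}
for all but at most $\eps|W|$ indices $w$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of $m$-element subsets of $[2m]$, and let $\mathcal X$ be the set of strictly increasing $m$-tuples of positive integers. To an increasing $2m$-tuple $g$ associate
\[
v(g)=\sum_{A\in\mathcal S}\big(\delta_{(A,\,g|_A)}-\delta_{(A,\,g|_{[m]})}\big)\in\ell_1(\mathcal S\times\mathcal X).
\]
We claim that $0$ belongs to the closed convex hull of the vectors $v(g)$. Otherwise, by the Hahn-Banach theorem, there is a bounded real function $F$ on $\mathcal S\times\mathcal X$ such that
\[
\sum_{A\in\mathcal S}\big(F(A,g|_A)-F(A,g|_{[m]})\big)\ge1,\qquad\forall\ g .
\]
By Ramsey's theorem, there is an infinite set of integers on whose $m$-tuples each of the finitely many functions $F(A,\cdot)$ oscillates by less than $1/|\mathcal S|$. Choosing $g$ from this set gives a contradiction.

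Thus some convex combination of the $v(g)$ with rational coefficients has norm at most $\eps$. After repeating tuples, we may write it as the average over a finite family $(g^w)_{w\in W}$. For each $A$, the multisets $\{g^w|_A\}$ and $\{g^w|_{[m]}\}$ then agree except for at most $\eps|W|$ elements. This gives $\sigma_A$.
\end{proof}

\section{Estimates of square functions}\label{square}

This section is devoted to the following proposition. We fix $K=10^5$; only the fact that $K$ is an absolute constant matters.

\begin{proposition}\label{pieces}
Let $n\ge2$ and $r=Kn$. There exist a multiple $m\ge n^2$ of $n$, an orthonormal basis $(\psi_z)_{z\in Z}$ of $\ell_2^m$, integers
\[
0\le t_{z,1}\le\dots\le t_{z,r}\le m,\qquad z\in Z,
\]
and a projection $x$ on $\ell_2^m$, such that the vectors $\phi_{z,k}=(E_{t_{z,k}}-E_{t_{z,k-1}})\psi_z$, $2\le k\le r$, satisfy:
\begin{enumerate}[\rm(a)]
\item $\|\phi_{z,k}\|^2\le1/n$ for all $z$ and $k$;
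\item $\Tr x\le Km/n$ and $\sum_{z,k}x\phi_{z,k}\phi_{z,k}^*x\le Kn$;
\item $\sum_{z,k}\|x\phi_{z,k}\|^2\ge m/K$.
\end{enumerate}
\end{proposition}

We first describe an operation which increases the square function of the pieces, and then we iterate it.

\subsection{Interlacing copies of a basis}

\begin{definition}
A \emph{labelled basis} is an orthonormal basis $(\psi_z)_{z\in Z}$ of some $\ell_2^m$, together with maps $\kappa_z:[m]\to\Z$. Its \emph{pieces} and their masses are
\[
\psi_{z,k}=\mathbf 1_{\{\kappa_z=k\}}\psi_z,\qquad p_z(k)=\|\psi_{z,k}\|^2,\qquad k\in\Z .
\]
Each $p_z$ is a probability distribution on $\Z$. We put
\[
Y=\sum_{z,k}\psi_{z,k}\psi_{z,k}^*,\qquad \mu_j=\tr(Y^j),
\]
so that $\mu_1=1$. An index $z$ is \emph{ordered} if $\kappa_z$ is nondecreasing on the support of $\psi_z$.
\end{definition}

\begin{lemma}\label{double}
Consider a labelled basis of $\ell_2^m$ with $p_z(k)\le1/n$ for all $z$ and $k$, and let $\eps>0$. There is a labelled basis of $\ell_2^{m'}$, where $m'$ is an even multiple of $m$, with the following properties.
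\begin{enumerate}[\rm(i)]
\item Each new mass distribution is equal to $p_z$ or to $k\mapsto\frac12(p_z(k)+p_z(k-1))$, for some $z\in Z$.
\item The proportion of indices which are not ordered increases by at most $2\eps$.
\item The new moments satisfy
\[
\mu_2+\frac1{4m}\sum_{z,k}p_z(k)^2\le\mu_2'\le\mu_2+\frac1{2n},\qquad \mu_3'\le\mu_3+\frac3n\mu_2 .
\]
\end{enumerate}
\end{lemma}

\subsubsection*{Step 1: Matching the copies}
Let $z$ be ordered. Changing $\kappa_z$ outside the support of $\psi_z$, we may assume that $\kappa_z$ is nondecreasing on $[m]$. Order the pairs $(s,i)\in[m]\times\{0,1\}$ lexicographically according to
\begin{equation}\label{lex}
(\kappa_z(s),\,i,\,s),
\end{equation}
and let $\iota_z(s,i)\in[2m]$ be the rank of $(s,i)$. For fixed $i$, the map $s\mapsto\iota_z(s,i)$ is increasing. Denote its range by $A_z^i$.

Take $(g^w)_{w\in W}$ and the permutations $\sigma_A$ from Lemma \ref{ramsey}. Identify $Z$ with $\Z/m\Z$ and put $\Omega=W\times Z$. Define a permutation $\pi_z$ of $\Omega$ by
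\[
\pi_z(\sigma_{A_z^0}w,\,y)=(\sigma_{A_z^1}w,\,y+z).
\]
If $z$ is not ordered, put $\pi_z(w,y)=(w,y+z)$. Let $\Pi_z=\sum_{o\in\Omega}\delta_o\delta_{\pi_zo}^*$ be the corresponding permutation matrix. Because of the shift in the second coordinate,
\begin{equation}\label{orth}
\Tr(\Pi_z\Pi_{z'}^*)=\Tr(\Pi_z^*\Pi_{z'})=|\Omega|\,\delta_{z,z'} .
\end{equation}

\subsubsection*{Step 2: The new basis}
The new set of coordinates is $[m]\times\{0,1\}\times\Omega$, so $m'=2|\Omega|m$. Give the point $(s,i,(w,y))$ the \emph{height} $g^w_s$. We identify the set of coordinates with $[m']$ by listing its points in nondecreasing order of height, breaking ties arbitrarily.

For $z\in Z$, $o\in\Omega$ and a sign $\pm$, define
\[
\psi'_{z,o,\pm}=\psi_z\otimes\frac{\delta_{(0,o)}\pm\delta_{(1,\pi_zo)}}{\sqrt2}.
\]
For each $z$ the second factors form an orthonormal basis of $\ell_2(\{0,1\}\times\Omega)$. Hence these vectors form an orthonormal basis of $\ell_2^{m'}$. To a point $(s,i,o')$ we assign the label $\kappa_z(s)$ if the sign is $+$, and the label $\kappa_z(s)+i$ if the sign is $-$. The pieces with label $k$ are therefore
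\begin{equation}\label{newpieces}
\frac{\psi_{z,k}\otimes\delta_{(0,o)}+\psi_{z,k}\otimes\delta_{(1,\pi_zo)}}{\sqrt2}
\quad\text{and}\quad
\frac{\psi_{z,k}\otimes\delta_{(0,o)}-\psi_{z,k-1}\otimes\delta_{(1,\pi_zo)}}{\sqrt2},
\end{equation}
respectively. This proves (i).

Suppose that $z$ is ordered and that $o=(\sigma_{A_z^0}w,y)$, where $w$ satisfies \eqref{match} for both $A_z^0$ and $A_z^1$. For a given ordered $z$, this covers all but a proportion $2\eps$ of the points $o$. Then $(s,0,o)$ has height $g^w_{\iota_z(s,0)}$, and $(s,1,\pi_zo)$ has height $g^w_{\iota_z(s,1)}$. So the support of $\psi'_{z,o,\pm}$ is ordered as in \eqref{lex}. Both $\kappa_z(s)$ and $\kappa_z(s)+i$ are nondecreasing for that order. Hence both new indices $(z,o,\pm)$ are ordered, which proves (ii).

\subsubsection*{Step 3: Estimates of the moments}
By \eqref{newpieces}, the new square function has the following block form with respect to $i\in\{0,1\}$:
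\[
Y'=\begin{pmatrix}Y\otimes1&B\\B^*&Y\otimes1\end{pmatrix},\qquad
B=\sum_zB_z\otimes\Pi_z,\qquad
B_z=\frac12\sum_k\psi_{z,k}(\psi_{z,k}-\psi_{z,k-1})^*.
\]
Expanding $Y'^2$ and $Y'^3$ and using \eqref{orth}, we obtain
\begin{equation}\label{moments}
\mu_2'=\mu_2+\frac1m\sum_z\Tr(B_zB_z^*),\qquad
\mu_3'=\mu_3+\frac3{2m}\sum_z\Tr\big(Y(B_zB_z^*+B_z^*B_z)\big).
\end{equation}
The pieces of $\psi_z$ are mutually orthogonal, so
\[
\Tr(B_zB_z^*)=\frac14\sum_k\big(p_z(k)^2+p_z(k)p_z(k-1)\big).
\]
This number lies between $\frac14\sum_kp_z(k)^2$ and $\frac1{2n}$, which gives the estimates for $\mu_2'$.

Define $\Phi_z:\ell_2(\Z)\to\ell_2^m$ by $\Phi_z\delta_k=\psi_{z,k}$, and let $T$ be the shift $\delta_{k-1}\mapsto\delta_k$. Then $B_z=\frac12\Phi_z(1-T)\Phi_z^*$ and $\|\Phi_z\|^2\le1/n$. Hence both $B_zB_z^*$ and $B_z^*B_z$ are at most $\frac1n\Phi_z\Phi_z^*$. Since $\sum_z\Phi_z\Phi_z^*=Y$, the estimate for $\mu_3'$ follows from \eqref{moments}. This proves Lemma \ref{double}. \qed

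\subsection{Proof of Proposition \ref{pieces}}

\subsubsection*{Step 4: Iteration}
Start with the discrete Fourier basis of $\ell_2^n$ and the labels $\kappa_z(s)=s$. Every index is ordered, every $p_z$ is uniform on $[n]$, and $Y=1$. Apply Lemma \ref{double} $n^2$ times, with $\eps=1/(2Kn^2)$.

By (i), at every stage each $p_z$ is the convolution of the uniform distribution on $[n]$ with a binomial distribution with parameters $j\le n^2$ and $1/2$. In particular $p_z(k)\le1/n$, so the lemma can indeed be applied again. Moreover,
\begin{equation}\label{var}
\operatorname{Var}(p_z)\le\frac{n^2}{12}+\frac{n^2}4=\frac{n^2}3 .
\end{equation}
By Chebyshev's inequality, $p_z$ gives mass at least $2/3$ to an open interval of length $2n$. This interval contains at most $2n$ integers, so the Cauchy-Schwarz inequality yields
\[
\sum_kp_z(k)^2\ge\frac{2}{9n}.
\]
Thus each application of the lemma increases $\mu_2$ by at least $\frac1{18n}$ and at most $\frac1{2n}$. In particular $\mu_2\le1+\frac n2\le n$ at every stage, and each application increases $\mu_3$ by at most $3$. The final labelled basis therefore satisfies
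\begin{equation}\label{final}
\frac n{18}\le\mu_2\le n,\qquad \mu_3\le4n^2 .
\end{equation}
Its dimension $m$ is a multiple of $n$ and is at least $n2^{n^2}\ge n^2$. By (ii), at most $m/K$ of its indices are not ordered.

\subsubsection*{Step 5: Choice of the projection and of the cuts}
Consider the probability measure $\mathbb P(I)=\tr(Y\mathbf 1_I(Y))$ on $[0,\infty)$. Its first two moments are $\mu_2$ and $\mu_3$. By \eqref{final} and the inequalities of Paley-Zygmund and Markov,
\[
\mathbb P\big([n/36,\infty)\big)\ge\frac{(n/36)^2}{4n^2}=\frac1{5184},\qquad \mathbb P\big((Kn,\infty)\big)\le\frac1K .
\]
Put $x=\mathbf 1_{[n/36,\,Kn]}(Y)$. Then
\begin{equation}\label{xprop}
\Tr x\le\frac{36m}n,\qquad xYx\le Kn,\qquad \sum_{z,k}\|x\psi_{z,k}\|^2=\Tr(xY)\ge\Big(\frac1{5184}-\frac1K\Big)m .
\end{equation}

If $z$ is not ordered, put $t_{z,k}=0$ for all $k$. If $z$ is ordered, choose $r-1$ consecutive integers $k_z+2,\dots,k_z+r$ which include all integers at distance less than $(r-1)/2$ from the mean of $p_z$. Define
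\[
t_{z,k}=\max\big(\{0\}\cup\{s\in\operatorname{supp}\psi_z:\ \kappa_z(s)\le k_z+k\}\big),\qquad 1\le k\le r .
\]
Then $\phi_{z,k}=\psi_{z,k_z+k}$ for $2\le k\le r$. By \eqref{var}, the pieces of $\psi_z$ which are left out have total mass at most
\[
\frac{n^2/3}{((r-1)/2)^2}\le\frac1K .
\]
The nonzero vectors $\phi_{z,k}$ thus form a subfamily of the pieces, and the omitted pieces have total mass at most $2m/K$. Properties (a) and (b) follow at once. Property (c) follows from \eqref{xprop}, since $\frac1{5184}\ge\frac4K$. \qed

\section{Estimates of partial sums where $1<p<4/3$}\label{partial}

We now convert the cuts of Proposition \ref{pieces} into band truncations of a single matrix.

\begin{proposition}\label{bands}
Let $n\ge2$ and $N_0\ge1$ be integers. There exist $a\in M_\nu$, a diagonal integer matrix $D\in M_\nu$, and a set $L$ with $\nu/2\le|L|\le\nu$, together with vectors $\varphi_\ell,\Psi_\ell\in\C^\nu$ and integers $N_0\le N_\ell'\le N_\ell$ for $\ell\in L$, such that the following holds. Every nonzero entry of $a$ has frequency at least $N_0$, and the matrices $a_\ell=\Delta_{N_\ell}a-\Delta_{N'_\ell}a$ satisfy:
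\begin{enumerate}[\rm(i)]
\item $\|a\|_p\lesssim n^{\frac32-\frac2p}$ for $1\le p\le2$;
\item $\frac1{|L|}\sum_\ell\langle\varphi_\ell,a_\ell\Psi_\ell\rangle\ge c_0$, where $c_0>0$ is an absolute constant;
\item $\|a_\ell^*\varphi_\ell\|\le1$ for all $\ell$;
\item $F=\sum_\ell\varphi_\ell\varphi_\ell^*$ and $G=\sum_\ell\Psi_\ell\Psi_\ell^*$ satisfy $\|F\|_2+\|G\|_2\lesssim1$;
\item for every $\delta>0$ there is a projection $q\in M_\nu$ with $\tr(1-q)\le\delta$ and $\|a_\ell q\|\lesssim\delta^{-1/2}$ for all $\ell$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{bands}}
We keep the notation of Proposition \ref{pieces}, and we put $\phi_{z,1}=\phi_{z,r+1}=0$. Let $d=Km/n$. This is an integer, and
\begin{equation}\label{dims}
\Tr x\le d,\qquad \frac rd=\frac{n^2}m\le1 .
\end{equation}

\subsubsection*{Step 1: A random isometry}
Define $W_z:\C^r\to\ell_2^m$ by
\[
W_z\delta_k=\frac{\sqrt n}2\,x(\phi_{z,k}-\phi_{z,k+1}),\qquad 1\le k\le r .
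\]
The vectors $\phi_{z,k}$, $2\le k\le r$, are orthogonal, and the difference operator has norm at most $2$. So (a) and (b) of Proposition \ref{pieces} give
\begin{equation}\label{W}
\|W_z\|\le1,\qquad \sum_zW_zW_z^*\le Kn^2 .
\end{equation}
Summation by parts shows that
\[
\xi_z:=\frac1{\sqrt r}\sum_{k=1}^rE_{t_{z,k}}W_z\delta_k=\frac1{2\sqrt K}\sum_{k=2}^r(E_{t_{z,k}}-E_{t_{z,k-1}})x\phi_{z,k}.
\]
The terms on the right have disjoint supports. Therefore
\begin{equation}\label{xi}
\|\xi_z\|\le1,\qquad \gamma_z:=\langle\xi_z,\psi_z\rangle=\frac1{2\sqrt K}\sum_k\|x\phi_{z,k}\|^2\in[0,1].
\end{equation}

Let $\mathcal G=\C^d\oplus\C^d$. Choose a partial isometry $J:\ell_2^m\to\mathcal G$ with $J^*J=x$ and with range in the first summand. Let $z$ be uniformly distributed on $Z$. Let $U$ be an independent, Haar distributed isometry from $\C^r$ into the second summand. Put
\[
V^{(0)}=JW_z+U(1-W_z^*W_z)^{1/2}.
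\]
This is an isometry from $\C^r$ into $\mathcal G$, and $J^*V^{(0)}=W_z$. The matrix $\E\,V^{(0)}V^{(0)*}$ is block diagonal because $\E U=0$. Its first block is at most $Kn^2/m$ by \eqref{W}, and its second block is at most $r/d$. By \eqref{dims}, it is at most $Kr/d$.

Put $\rho=1/(2K)$ and
\[
Q=\frac1{1-\rho}\Big(\frac r{2d}\,1_{\mathcal G}-\rho\,\E\,V^{(0)}V^{(0)*}\Big).
\]
Then $0\le Q\le1$ and $\Tr Q=r$. Hence $Q$ is a convex combination of projections of rank $r$. In other words, $Q=\E\,V^{(1)}V^{(1)*}$ for some random isometry $V^{(1)}:\C^r\to\mathcal G$.

Define a random pair $(\zeta,V)$ to be $(z,V^{(0)})$ with probability $\rho$, and $(*,V^{(1)})$ otherwise. For the additional symbol $*$ we put $\psi_*=\xi_*=0$, $\gamma_*=0$ and $t_{*,k}=0$. We then have
\begin{equation}\label{tight}
\E\,VV^*=\frac r{2d}\,1_{\mathcal G},\qquad \E\,\psi_\zeta\psi_\zeta^*=\frac\rho m\,1,\qquad \frac1{\sqrt r}\sum_{k=1}^rE_{t_{\zeta,k}}J^*V\delta_k=\xi_\zeta .
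\end{equation}
By \eqref{xi} and Proposition \ref{pieces}(c),
\begin{equation}\label{mean}
\E\,\gamma_\zeta\ge\frac{\rho}{2K^{3/2}}=:2c_0 .
\end{equation}

\subsubsection*{Step 2: The matrix $a$}
Let $M=\lceil m(2d/r)^{r-1}\rceil$. Take independent copies $(\zeta_{j\omega},V_{j\omega})$ of $(\zeta,V)$, for $j\in[M]$ and $\omega\in[r]$. Put
\[
\mathcal E=\ell_2([M]\times[r]^r),\qquad
\mathcal H=\bigoplus_{\omega=1}^r\mathcal H_\omega,\qquad
\mathcal H_\omega=\mathcal G^{\otimes(\omega-1)}\otimes\ell_2^m\otimes\mathcal G^{\otimes(r-\omega)} .
\]
We identify $\mathcal E\oplus\mathcal H$ with $\C^\nu$, using the natural product bases. With $\nu_0=\dim\mathcal H=rm(2d)^{r-1}$, we have
\begin{equation}\label{nu}
\nu_0\le\dim\mathcal E=Mr^r\le2\nu_0,\qquad \nu=Mr^r+\nu_0 .
\end{equation}
In tensors belonging to $\mathcal H_\omega$, we will write the $\omega$-th factor first.

Let $V_j=\bigotimes_\omega V_{j\omega}$, an isometry from $\ell_2([r]^r)$ into $\mathcal G^{\otimes r}$. Let $J_\omega:\mathcal H_\omega\to\mathcal G^{\otimes r}$ act as $J$ on the $\omega$-th factor and as the identity on the others. Define $a:\mathcal H\to\mathcal E$ to be the matrix with blocks
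\[
a^{j\omega}=V_j^*J_\omega,\qquad j\in[M],\ \omega\in[r],
\]
and extend it by zero on $\mathcal E$.

Thus $a=uv$, where $u$ is the column of the $V_j^*$ and $v$ is the row of the $J_\omega$. Since $\Tr(u^*u)=Mr^r\le\nu$ and $\|v\|^2\le r$, we get $\|a\|_2^2\le r=Kn$. Also $a$ factors through $\mathcal G^{\otimes r}$, so
\[
\frac{\operatorname{rank}a}\nu\le\frac{(2d)^r}{2\nu_0}=\frac d{rm}=\frac1{n^2}.
\]
Now (i) follows from \eqref{rank}.

\subsubsection*{Step 3: The frequencies}
Let $D$ act on the basis vector $\delta_{j,\mathbf k}$ of $\mathcal E$, where $\mathbf k=(k_1,\dots,k_r)$, by the integer
\[
\sum_{\omega'=1}^rt_{\zeta_{j\omega'},k_{\omega'}}-2r^2mj .
\]
On a basis vector of $\mathcal H_\omega$ whose $\omega$-th factor is $\delta_s$, let $D$ act by $N_0+2rm\omega+s$. The corresponding entry of $a^{j\omega}$ has frequency
\begin{equation}\label{freq}
\Gamma_{j\omega}+s-\sum_{\omega'=1}^rt_{\zeta_{j\omega'},k_{\omega'}},\qquad\text{where }\ \Gamma_{j\omega}=N_0+2rm(jr+\omega).
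\end{equation}
This frequency lies in $(\Gamma_{j\omega}-rm,\ \Gamma_{j\omega}+m]$. These intervals are pairwise disjoint and lie to the right of $N_0$.

Let $L$ be the set of triples $\ell=(j,\omega,\mathbf i)$ with $j\in[M]$, $\omega\in[r]$ and $\mathbf i=(i_{\omega'})_{\omega'\ne\omega}\in[r]^{r-1}$. Then $|L|=Mr^r$, which lies between $\nu/2$ and $\nu$ by \eqref{nu}. Put
\[
N_\ell'=\Gamma_{j\omega}-rm,\qquad N_\ell=\Gamma_{j\omega}-\sum_{\omega'\ne\omega}t_{\zeta_{j\omega'},i_{\omega'}} .
\]
By \eqref{freq}, the matrix $a_\ell$ is supported in the block $(j,\omega)$. In the row $(j,\mathbf k)$ it retains exactly the entries for which $s\le t_\ell(\mathbf k)$, where
\[
t_\ell(\mathbf k)=t_{\zeta_{j\omega},k_\omega}+\sum_{\omega'\ne\omega}\big(t_{\zeta_{j\omega'},k_{\omega'}}-t_{\zeta_{j\omega'},i_{\omega'}}\big).
\]
That is,
\begin{equation}\label{rows}
a_\ell^*\delta_{j,\mathbf k}=\big(E_{t_\ell(\mathbf k)}J^*V_{j\omega}\delta_{k_\omega}\big)\otimes\bigotimes_{\omega'\ne\omega}V_{j\omega'}\delta_{k_{\omega'}} .
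\end{equation}

\subsubsection*{Step 4: The test vectors}
For $\ell=(j,\omega,\mathbf i)$, define
\[
\varphi_\ell=\frac1{\sqrt r}\sum_{\mathbf k:\ k_{\omega'}=i_{\omega'}\ \forall\,\omega'\ne\omega}\delta_{j,\mathbf k}\in\mathcal E,\qquad
\Psi_\ell=\psi_{\zeta_{j\omega}}\otimes\bigotimes_{\omega'\ne\omega}V_{j\omega'}\delta_{i_{\omega'}}\in\mathcal H_\omega .
\]
On the support of $\varphi_\ell$ we have $t_\ell(\mathbf k)=t_{\zeta_{j\omega},k_\omega}$. Hence \eqref{rows} and \eqref{tight} give
\[
a_\ell^*\varphi_\ell=\xi_{\zeta_{j\omega}}\otimes\bigotimes_{\omega'\ne\omega}V_{j\omega'}\delta_{i_{\omega'}} .
\]
By \eqref{xi}, this proves (iii), and it shows that $\langle\varphi_\ell,a_\ell\Psi_\ell\rangle=\gamma_{\zeta_{j\omega}}$. The average in (ii) is therefore a random variable with values in $[0,1]$. Its mean is at least $2c_0$ by \eqref{mean}, so (ii) holds with probability at least $c_0$.

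We turn to (iv). On each of the $M$ copies of $\ell_2([r]^r)=(\C^r)^{\otimes r}$, the operator $F$ equals $\sum_\omega P_\omega$, where $P_\omega$ projects the $\omega$-th factor onto the constant vector. The normalized trace of $(\sum_\omega P_\omega)^2$ is $1+(r-1)/r$. Hence $\|F\|_2^2\le2$.

The operator $G$ vanishes on $\mathcal E$ and leaves each $\mathcal H_\omega$ invariant. On $\mathcal H_\omega$ it equals $\sum_jR_{j\omega}$, where
\[
R_{j\omega}=\psi_{\zeta_{j\omega}}\psi_{\zeta_{j\omega}}^*\otimes\bigotimes_{\omega'\ne\omega}V_{j\omega'}V_{j\omega'}^* .
\]
For fixed $\omega$ these are independent random projections. By \eqref{tight}, $\E R_{j\omega}$ is a multiple of the identity, and
\[
\sum_j\E R_{j\omega}=M\,\frac\rho m\Big(\frac r{2d}\Big)^{r-1}\le2\rho\le1 .
\]
Consequently,
\[
\E\Big(\sum_jR_{j\omega}\Big)^2=\sum_j\E R_{j\omega}+\sum_{j\ne j'}\E R_{j\omega}\,\E R_{j'\omega}\le2 .
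\]
Thus $\E\|G\|_2^2\le2$, and the probability that $\|G\|_2^2>4/c_0$ is at most $c_0/2$. We fix a realization for which (ii) holds and $\|G\|_2^2\le4/c_0$. This gives (iv).

\subsubsection*{Step 5: Estimate of $a_\ell q$}
Apply Lemma \ref{cuc} to $x$ with $\lambda=d/(\delta m)$, and call the resulting projection $q_0$. Then $\Tr(1-q_0)\le\delta m$. Let $q$ be the identity on $\mathcal E$, and let it act on each $\mathcal H_\omega$ as $q_0$ in the $\omega$-th factor. Then $\Tr(1-q)\le\delta\nu_0\le\delta\nu$.

Since $J^*=xJ^*$, formula \eqref{rows} gives $\|qa_\ell^*\delta_{j,\mathbf k}\|^2\le\lambda$. Two such vectors are orthogonal if their multi-indices differ at some $\omega'\ne\omega$, because $V_{j\omega'}$ is an isometry. So the columns of $qa_\ell^*$ split into mutually orthogonal groups of $r$ vectors. Hence
\[
\|a_\ell q\|^2\le r\lambda=\frac{K^2}\delta .
\]
This proves (v) and completes the proof of Proposition \ref{bands}. \qed

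\subsection{Compression by projections}
The lower bound (ii) persists after compression by a large projection. For Theorem \ref{main} we need this in a localized form.

Let $\N$ be a von Neumann algebra with a normal faithful tracial state. We equip $M_\nu\otimes\N$ with the product state $\tau$, and we let it act on $\C^\nu\otimes L_2(\N)$. We identify $M_\nu$ and $\N$ with subalgebras of $M_\nu\otimes\N$.

\begin{lemma}\label{robust}
There is an absolute constant $0<c_1<1$ with the following property. In the situation of Proposition \ref{bands}, let $h\in\N$ be a nonzero positive contraction, and let $e\in M_\nu\otimes\N$ be a projection with
\[
\|(1-e)h\|_2\le c_1\|h\|_2^8 .
\]
Then there is a projection $e'\le e$ such that
\begin{equation}\label{pairing}
\Big|\frac1{|L|}\sum_\ell\big\langle e(\varphi_\ell\otimes h),\,a_\ell e'(\Psi_\ell\otimes h)\big\rangle\Big|\ge\frac{c_0}2\|h\|_2^2 .
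\end{equation}
Moreover, $\max_\ell\|ea_\ell e\|\ge c_0/2$.
\end{lemma}

\begin{proof}
Put $\eps=c_1\|h\|_2^8$ and $\delta=\eps^{1/2}$. Take $q$ from Proposition \ref{bands}(v), and let $e'=e\wedge q$. By \eqref{meet},
\[
\|(1-e')h\|_2\le\|(1-e)h\|_2+\|e-e'\|_2\le\eps+\delta^{1/2}\le2\eps^{1/4}.
\]
Write $\widehat\varphi_\ell=\varphi_\ell\otimes h$ and $\widehat\Psi_\ell=\Psi_\ell\otimes h$. By Proposition \ref{bands}(iv),
\[
\frac1{|L|}\sum_\ell\|(1-e)\widehat\varphi_\ell\|^2=\frac\nu{|L|}\,\tau\big(F\,h(1-e)h\big)\le2\|F\|_2\|(1-e)h\|_2\lesssim\eps .
\]
In the same way, $\frac1{|L|}\sum_\ell\|(1-e')\widehat\Psi_\ell\|^2\lesssim\eps^{1/4}$. Now
\[
\langle\varphi_\ell,a_\ell\Psi_\ell\rangle\|h\|_2^2-\langle e\widehat\varphi_\ell,a_\ell e'\widehat\Psi_\ell\rangle
=\langle a_\ell^*\widehat\varphi_\ell,(1-e')\widehat\Psi_\ell\rangle+\langle(1-e)\widehat\varphi_\ell,a_\ell e'\widehat\Psi_\ell\rangle .
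\]
We have $\|a_\ell^*\widehat\varphi_\ell\|\le\|h\|_2$ by (iii). We also have $\|a_\ell e'\widehat\Psi_\ell\|\lesssim\delta^{-1/2}\|h\|_2$ by (v), since $e'\le q$ and $\|\Psi_\ell\|\le1$. By the Cauchy-Schwarz inequality, the average over $\ell$ of the modulus of the right-hand side is
\[
\lesssim\big(\eps^{1/8}+\eps^{1/2}\delta^{-1/2}\big)\|h\|_2\lesssim c_1^{1/8}\|h\|_2^2 .
\]
If $c_1$ is small enough, \eqref{pairing} follows from (ii). The last assertion holds because $e'=ee'$ and the vectors $\widehat\varphi_\ell,\widehat\Psi_\ell$ have norm at most $\|h\|_2$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
For $j=1,2,\dots$, apply Proposition \ref{bands} with $n=2^j$. Denote the resulting objects by $a^{(j)}\in M_{\nu_j}$, $a_\ell^{(j)}$, $\alpha^{(j)}_\theta$, and so on. At the $j$-th stage, choose $N_0$ larger than all the frequencies and all the integers $N_\ell$ of the earlier stages.

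Realize $\RR$ as the infinite tensor product $\overline\bigotimes_{j\ge1}(M_{\nu_j},\tr)$, and let $\alpha_\theta=\bigotimes_j\alpha_\theta^{(j)}$. This is a trace preserving automorphism of $\RR$. Put
\[
f(\theta)=\sum_{j\ge1}j\,\alpha_\theta(a^{(j)}).
\]
For $1\le p<4/3$, we have
\[
\sum_jj\|a^{(j)}\|_p\lesssim\sum_jj\,2^{j(\frac32-\frac2p)}<\infty .
\]
So the series converges in $L_p(\RR)$, uniformly in $\theta$. Its terms are trigonometric polynomials with disjoint spectra. This proves (i). By \eqref{transfer} and the choice of $N_0$, for every index $\ell$ of the $j$-th stage,
\begin{equation}\label{difference}
S_{N_\ell}f(\theta)-S_{N_\ell'}f(\theta)=j\,\alpha_\theta(a^{(j)}_\ell).
\end{equation}

Fix $\theta\in\T$ and a nonzero projection $e\in\RR$, and put $\tilde e=\alpha_{-\theta}(e)$. Let $h_j$ be the trace preserving conditional expectation of $\tilde e$ onto the first $j-1$ factors. Then $0\le h_j\le1$ and $h_j\to\tilde e$ in $L_2(\RR)$. Hence
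\[
\|(1-\tilde e)h_j\|_2\le\|h_j-\tilde e\|_2\to0,\qquad \|h_j\|_2\to\|e\|_2>0 .
\]
For all large $j$ we may thus apply Lemma \ref{robust}, with $\N$ the tensor product of all factors except the $j$-th. It gives an index $\ell$ with $\|\tilde e a_\ell^{(j)}\tilde e\|\ge c_0/2$. By \eqref{difference},
\[
2\sup_N\|e\,S_Nf(\theta)\,e\|\ge\frac{c_0}2\,j .
\]
Letting $j\to\infty$ proves (ii).

Finally, let $e\in L_\infty(\T)\overline\otimes\RR$ be a nonzero projection. Then $e(\theta)\ne0$ on a set of positive measure, so (ii) gives $\sup_N\|e(S_Nf)e\|_\infty=\infty$. This contradicts (B) for large $\lambda$, and hence also (A). Since each $S_Nf$ is bounded, it contradicts (C) as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}]
Take $a$ and $D$ from Proposition \ref{bands}, and put $f_n(\theta)=\alpha_\theta(a)$. The estimate of $\|f_n\|_p$ follows from \eqref{transfer} and Proposition \ref{bands}(i).

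Let $c=\min\{c_1^2,c_0/4\}$, and suppose that $\tau(1-e)\le c$. Then $\tr(1-e(\theta))\le c_1^2$ on a set of positive measure. For $\theta$ in this set, apply Lemma \ref{robust} with $\N=\C$ and $h=1$ to the projection $\alpha_{-\theta}(e(\theta))$. We obtain
\[
\max_\ell\big\|e(\theta)\big(S_{N_\ell}f_n(\theta)-S_{N'_\ell}f_n(\theta)\big)e(\theta)\big\|\ge\frac{c_0}2 .
\]
Since $L$ is finite, it follows that $\sup_N\|e(S_Nf_n)e\|_\infty\ge c_0/4\ge c$.

If (B) held for $B(\ell_2)$, it would hold for every corner $M_\nu$ with the same constant, by \eqref{meet}. It is also unchanged when the trace is multiplied by a positive number. Taking $\lambda=c/2$, we would get $c<(2\gamma_p'\|f_n\|_p/c)^p$ for all $n$. This is false for $p<4/3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bht}]
By cyclicity of the trace, we may assume that $p_1<4/3$. Take the objects of Proposition \ref{bands}, and identify $L$ with a subset of $[\nu]$. Let $e=\mathbf 1_{[0,C_1]}(F+G)$. By (iv) and Chebyshev's inequality, $\tr(1-e)\le c_1^2$ if $C_1$ is a large absolute constant. Let $e'\le e$ be given by Lemma \ref{robust} with $\N=\C$ and $h=1$. Define matrices in $M_\nu$ by
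\[
b=\sum_{\ell\in L}(e'\Psi_\ell)\delta_\ell^*,\qquad b'=\sum_{\ell\in L}\delta_\ell(e\varphi_\ell)^* .
\]
Then $bb^*=e'Ge'\le C_1$ and $b'^*b'=eFe\le C_1$.

For a diagonal matrix $D''$ with entries in $\Z+\frac12$, put
\[
\Theta(D'')=\frac1\nu\sum_{i,j,\ell}\sgn(D_j-D_i+D''_\ell)\,a_{ij}b_{j\ell}b'_{\ell i}.
\]
Compare the two choices $D''_\ell=-N'_\ell-\frac12$ and $D''_\ell=-N_\ell-\frac12$ for $\ell\in L$; the other diagonal entries play no role. Since all frequencies of $a$ are positive, the difference of the two values of $\Theta$ is
\[
\frac2\nu\sum_{\ell\in L}\langle e\varphi_\ell,a_\ell e'\Psi_\ell\rangle .
\]
By \eqref{pairing}, one of the two choices satisfies $|\Theta(D'')|\ge c_0/4$. Fix it, and let
\[
X_1=\frac{-D}{\beta_1-\beta_3},\qquad X_2=\frac{D}{\beta_2-\beta_1},\qquad X_3=\frac{D''}{\beta_3-\beta_2}.
\]
Choose a nonzero, nonnegative Schwartz function $w$ whose Fourier transform is supported so close to $0$ that, for every $t$, the function $s\mapsto\prod_iw(t+\beta_is)$ has spectrum in $(-\frac12,\frac12)$. This choice is independent of $n$. Put
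\[
f_1(t)=w(t)e^{\ii tX_1}ae^{-\ii tX_2},\quad f_2(t)=w(t)e^{\ii tX_2}be^{-\ii tX_3},\quad f_3(t)=w(t)e^{\ii tX_3}b'e^{-\ii tX_1}.
\]
The trace in the definition of $\Lambda$ equals
\[
\prod_{k=1}^3w(t+\beta_ks)\sum_{i,j,\ell}e^{\ii s(D_j-D_i+D''_\ell)}a_{ij}b_{j\ell}b'_{\ell i}.
\]
All the numbers $D_j-D_i+D''_\ell$ have modulus at least $\frac12$. Hence
\[
\Lambda(f_1,f_2,f_3)=\ii\pi\nu\,\Theta(D'')\int_\R w(t)^3\,dt .
\]
On the other hand, since $\sum_i1/p_i=1$,
\[
\prod_{i=1}^3\|f_i\|_{L_{q_i}(\R;\mathsf S_{p_i})}=\nu\|a\|_{p_1}\|b\|_{p_2}\|b'\|_{p_3}\prod_{i=1}^3\|w\|_{q_i}\lesssim\nu\,n^{\frac32-\frac2{p_1}}\prod_{i=1}^3\|w\|_{q_i}.
\]
The exponent of $n$ is negative. Letting $n\to\infty$ shows that no constant $C$ can exist.
\end{proof}

\end{document}
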